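\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\per}{{\rm per}\,}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Breakdown time of the WKB approximation for chaotic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long the semiclassical WKB approximation follows a wave
packet under a nonlinear chaotic map without caustics (an analytic perturbed
cat map). We prove that the sum over classical trajectories of $t$ steps
differs from the quantum propagator by $O(\hbar t)$ in operator norm, as long
as $\hbar t$ is bounded. The approximation therefore holds for all
$t\ll A/\hbar$, with $A$ a typical classical action, far beyond the
logarithmic Ehrenfest times. In one dimension this scale is the Heisenberg
time, and it is sharp for every nonlinear map of the class: in mean square the
error is a phase factor $e^{i\Omega\hbar t/A}$, with a classical constant
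$\Omega>0$.
\end{abstract}

\maketitle

A wave packet in a chaotic system follows a single classical trajectory only
up to the Ehrenfest time, of order $\lambda^{-1}\ln(A/\hbar)$
\cite{Zaslavsky}. Here $\lambda$ is the Lyapunov exponent and $A$ is a typical
action. At later times the wave function is approximated by a sum over many
trajectories, as in the WKB method of Berry and Balazs \cite{Berry}. It is
hard to say how long this sum remains correct. The absolute values of its
terms add up to about $e^{\lambda t/2}$, so an error estimate made term by
term becomes useless after a logarithmic time.

Silvestrov and Beenakker \cite{SB} distinguished three times
$\tau_i=c_i\lambda^{-1}\ln(A/\hbar)$. The packet stays Gaussian up to
$c_1=1/6$ \cite{CR} and small up to $c_2=1/2$. They placed the breakdown of
the WKB approximation at $c_3=7/6$, when neighboring branches of the Wigner
function merge. Tomsovic and Heller \cite{TH} objected, on geometric and
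numerical grounds, that $\tau_3$ is a power of $\hbar$, such as
$\hbar^{-1/3}$ in the presence of caustics. For maps without caustics Kaplan
\cite{Kaplan98,Kaplan04} predicted accuracy up to the Heisenberg time
$\sim A/\hbar$, assuming that errors add incoherently. Proofs have reached
less far. Faure \cite{Faure} obtained the trace formula of nonlinear
hyperbolic maps for any multiple of $\ln(A/\hbar)$, and the results of
Refs.~\cite{recent} also concern logarithmic times. Schubert \cite{Schubert}
reached $\hbar^{-1/2}$ for states on an unstable manifold in the homogeneous
case of constant negative curvature, and suggested that $\hbar^{-1}$ should be
attainable. Faure and Tsujii \cite{FT} built from a hyperbolic map an operator
that obeys the trace formula at all large times and agrees with a standard
quantization, per time step, up to a small power of $\hbar$. Here we prove,
for a class of nonlinear maps that includes the one simulated in
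Ref.~\cite{Kaplan98}, that $\tau_3$ is exactly of order $A/\hbar$. To our
knowledge neither the lower nor the upper bound has been proved before for a
nonlinear chaotic map.

We first take one degree of freedom on the unit torus, so that $A=1$. The
classical map is
\begin{equation}\label{map}
x_{j+1}=p_j+\Phi'(x_j),\qquad p_{j+1}=-x_j,\qquad
\Phi(x)=\tfrac12mx^2+V(x),
\end{equation}
with $m$ an integer and $V$ real analytic of period one. In terms of the
momentum $p+x$, this is a rotator kicked by the force $(m-2)x+V'(x)$. We do
not take $V$ to be small. We assume only that
\begin{equation}\label{mu}
\mu\equiv\min\Phi''>2,
\end{equation}
and we put $\theta=2/\mu<1$. A tangent vector with
$|\delta x_j|\ge|\delta x_{j-1}|$ has
$|\delta x_{j+1}|\ge(\mu-1)|\delta x_j|$, and likewise backwards in time. The
map is therefore uniformly hyperbolic, hence ergodic \cite{Anosov}. It is
quantized \cite{HB,Kaplan98} for $\hbar=1/(2\pi N)$, with $N$ even, by the
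unitary matrix
\begin{equation}\label{U}
U(x,x')=(iN)^{-1/2}e^{i[\Phi(x')-xx']/\hbar},\qquad
x,x'\in\Lambda=\{0,1/N,\dots,1-1/N\}.
\end{equation}

Trajectories on the real line are stationary points of the action
$S=\sum_{j=0}^{t-1}[\Phi(x_j)-x_jx_{j+1}]$. Its Hessian $H$ in the $n=t-1$
intermediate positions has $\Phi''(x_j)$ on the diagonal and $-1$ next to it.
We write $H_0$ for this matrix at $V=0$. Since $H\ge\mu-2$, exactly one
trajectory leads from $x_0$ to $x_t+l$ for each integer $l$. A unit shift of
$p_0$ changes $l$ by $\det H_0$. The WKB (Van Vleck) propagator on the torus
is thus
\begin{equation}\label{G}
G_t(x_t,x_0)=(iN)^{-1/2}\sum_{l=0}^{\det H_0-1}(\det H)^{-1/2}e^{iS/\hbar},
\qquad x_0,x_t\in\Lambda,
\end{equation}
with $G_0=1$ and $G_1=U$. We will prove that in operator norm
\begin{equation}\label{main1}
\|G_t-U^t\|\le C\hbar t\,e^{C\hbar t}\qquad\text{for all }t\ge0 .
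\end{equation}
Throughout, $C$ denotes positive constants that depend only on $\Phi$, and
$\hbar$ is smaller than such a constant. In the norm
$\|X\|_2^2=N^{-1}{\rm Tr}\,X^\dagger X$ we will also prove, for every fixed
$\Theta$, that
\begin{equation}\label{main2}
\lim_{\hbar\to0}\ \max_{t\le\Theta/\hbar}\|G_t-e^{i\Omega\hbar t}U^t\|_2=0,
\qquad\Omega>0\ \text{unless $V$ is constant}.
\end{equation}
Both statements will then be transferred to Gaussian wave packets.

Our starting point is an exact representation of $G_t$ as a weighted quantum
path sum,
\begin{equation}\label{Z}
Z_t[B](y_t,y_0)=\sum_{y_1,\dots,y_n\in\Lambda}B(y)\prod_{j=0}^nU(y_{j+1},y_j).
\end{equation}
Note that $Z_t[1]=U^t$. Fix the end points $y_0,y_t\in\Lambda$. For
$\nu\in\mathbb R^n$ let $x(\nu)$ be the unique solution of $\nabla S=\nu$, and
let $F(\nu)$ be the value of $(\det H)^{-1/2}e^{i(S-\nu\cdot x)/\hbar}$ at
that point. The terms in Eq.~(\ref{G}) are $F(le_n)$, where $e_j$ are the unit
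vectors. For integer vectors $\nu,k$ one has $x(\nu+H_0k)=x(\nu)+k$. Under
this shift $S-\nu\cdot x$ changes by
$-\frac12k\cdot H_0k-k\cdot\nu-k_1y_0-k_ny_t$, which is a multiple of $1/N$.
So $F$ is well defined on the group $\mathbb Z^n/H_0\mathbb Z^n$. This group
has order $\det H_0$, and it is generated by $e_n$ through the relations
$e_{j-1}=me_j-e_{j+1}$ (with $e_{n+1}=0$).

Choose a smooth function $\chi$ of compact support with
$\sum_k\chi(x+k)=1$. Poisson summation, followed by the substitution
$x(\nu)=y+\xi$ with $d\nu=\det H\,d\xi$, gives
\begin{gather}
\sum_lF(le_n)=\sum_{\nu\in\mathbb Z^n}\chi(x(\nu))F(\nu)
=\sum_{y\in N^{-1}\mathbb Z^n}e^{iS(y)/\hbar}\int d\xi\,\chi(y+\xi)
[\det H(y+\xi)]^{1/2}e^{-iD/\hbar},\label{Poisson}\\
D=S(y)-S(y+\xi)+\xi\cdot\nabla S(y+\xi)
=\sum_{j=1}^n\Delta(y_j,\xi_j)-\sum_{j=1}^{n-1}\xi_j\xi_{j+1},
\end{gather}
where $\Delta(y,\xi)=\int_0^\xi u\,\Phi''(y+u)\,du$. On the lattice all
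factors except $\chi$ have period one in each $y_j$. Summing over the periods
we obtain
\begin{equation}\label{B}
G_t=Z_t[B],\qquad
B(y)=(iN)^{n/2}\int_{\mathbb R^n}d\xi\,[\det H(y+\xi)]^{1/2}e^{-iD/\hbar}.
\end{equation}
This oscillatory integral does not depend on the way it is smoothly cut off.
Indeed, $|\nabla_\xi D|=|H\xi|\ge(\mu-2)|\xi|$, and all higher derivatives of
$D$ are $O(1+|\xi|)$, so each partial integration gains a factor $1/|\xi|$. We
may therefore define it by a factor $e^{-\epsilon\xi^2}$ with $\epsilon\to0$.

To make use of unitarity we measure $B$ in the projective tensor norm
\cite{Varopoulos}. For a function $X(y_0,\dots,y_n)$ with values in a Banach
space, let $\|X\|_*$ be the infimum of $\sum_i\|X_i\|$ over all expansions
$X=\sum_iX_i\prod_jb_{ij}(y_j)$, with constant $X_i$ and periodic scalar
functions $|b_{ij}|\le1$. This norm is submultiplicative. For a function of a
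single variable it is controlled, through the Fourier series, by the function
and its first two derivatives. Because
$Z_t[\prod_jb_j(y_j)]=Ub_nU\cdots b_1Ub_0$ is a product of contractions,
\begin{equation}\label{ZB}
\|Z_t[X]\|\le\|X\|_*
\end{equation}
for scalar $X$. It remains to bound $\|B-1\|_*$.

We need this norm first for the inverse $g=H^{-1}(y)$ on a chain of $k$
consecutive sites. The Neumann series writes $g_{ij}$ as a sum over
nearest-neighbor walks from $i$ to $j$, with a factor $1/\Phi''(y_l)$ for each
visit to a site $l$. Hence $\|g_{ij}\|_*\le\bar g_{ij}$, where $\bar g$ is the
inverse for $\Phi''\equiv\mu$. Walks of at least $l$ steps from a given site
contribute at most $C\theta^l$. The numbers $X_j=\bar g_{j1}+\bar g_{jk}$
satisfy $\mu X_j=X_{j-1}+X_{j+1}$ with $X_0=X_{k+1}=1$, so their maximum is at
most $\theta$. Therefore
\begin{equation}\label{gbar}
\bar g_{11}+\bar g_{1k}=\bar g_{kk}+\bar g_{1k}\le\theta,\qquad
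\bar g_{1k}\le C\theta^k .
\end{equation}

Next we make the integral (\ref{B}) absolutely convergent. Put
$\kappa=(\mu-2)/4$, and choose $\delta>0$ such that $\Phi$ is analytic and
$|\Phi''(x+iu)-\Phi''(x)|\le\kappa$ for $|u|\le\delta$. We move each $\xi_j$
to the contour
\begin{equation}\label{contour}
\xi(s)=\sqrt\hbar\,[s-ih(s)],\qquad h(s)=s\min(1,R/|s|),\qquad
R=\delta/\sqrt\hbar .
\end{equation}
Write $q=sh(s)\ge\min(s^2,|s|)$, and let $\xi',q'$ refer to a second point
$s'$. Then
\begin{equation}\label{decay}
|e^{i\xi\xi'/\hbar}|=e^{sh(s')+s'h(s)}\le e^{q+q'},\qquad
|e^{-i\Delta(y,\xi)/\hbar}|\le e^{-(2+2\kappa)q}.
\end{equation}
The first inequality holds because $h$ is nondecreasing. The second follows
from
\[
\hbar^{-1}{\rm Im}\,\Delta=-{\rm Re}\int_0^{h(s)}(s-iu)\,
\Phi''\bigl(y+\sqrt\hbar(s-iu)\bigr)\,du\le-(\mu-\sqrt2\kappa)q .
\]
The deformation is allowed at $\epsilon>0$, since
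${\rm Im}\,D=O(1+|\xi|)$ in the strip. On the new contour
$|e^{-\epsilon\xi^2-iD/\hbar}|\le e^{-2\kappa\sum_jq_j}$, so we can put
$\epsilon=0$.

The determinant becomes multiplicative if one keeps track of a slope variable
$r$, an idea of Cvitanovi\'c and Vattay \cite{CV} that is also used in
Ref.~\cite{FT}. On the Banach algebra of power series
$\varphi(r)=\sum_l\varphi_lr^l$, with norm $\sum_l|\varphi_l|$, define
\begin{equation}
[K(x)\varphi](r)=[\Phi''(x)-r]^{1/2}\,
\varphi\Bigl(\frac1{\Phi''(x)-r}\Bigr).
\end{equation}
The argument of $\varphi$ has norm $1/(|\Phi''|-1)<1$, so $K(x)$ is bounded
and analytic for $|{\rm Im}\,x|\le\delta$. Gaussian elimination of the
tridiagonal matrix $H-re_1e_1^T$ gives
\begin{equation}\label{J}
\begin{gathered}
K(x_1)\cdots K(x_k)=(\det H)^{1/2}J(g_{11},g_{1k},g_{kk}),\\
[J(a,b,c)\varphi](r)=(1-ra)^{1/2}\,\varphi\Bigl(c+\frac{rb^2}{1-ra}\Bigr).
\end{gathered}
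\end{equation}
For $\varphi=1$ and $r=0$ this product supplies the analytic continuation of
$(\det H)^{1/2}$ needed above.

Now consider bounded continuous functions $\varphi(s;r)$ of $s$ with values in
this algebra, normed by the supremum over $s$. On them we define the transfer
operator $T(y)$ by the kernel
\begin{equation}\label{T}
T(s,s')=(iN)^{1/2}\frac{d\xi'}{ds'}
\exp\Bigl(\frac i\hbar[\xi\xi'-\Delta(y,\xi')]+(1+\kappa)(q'-q)\Bigr)K(y+\xi').
\end{equation}
By Eq.~(\ref{decay}), $\|T(s,s')\|\le Ce^{-\kappa(q+q')}$. With $T_j=T(y_j)$,
the functional $\ell\varphi=\varphi(0;0)$, and the vector
$v_\hbar=e^{-(1+\kappa)q}$, Eq.~(\ref{B}) reads
\begin{equation}\label{BT}
B=\ell\,T_1T_2\cdots T_n\,v_\hbar .
\end{equation}
The difference between $v_\hbar$ and $v=e^{-(1+\kappa)s^2}$ has norm at most
$e^{-R^2}$.

For $|s|,|s'|\le R$ the kernel (\ref{T}) equals
\[
\pi^{-1/2}\exp\Bigl(2ss'+(1+\kappa)(s'^2-s^2)
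-2s'^2\int_0^1u\,\Phi''(y+u\xi')\,du\Bigr)K(y+\xi').
\]
It depends on $\hbar$ only through $\xi'=(1-i)\sqrt\hbar\,s'$. Its derivatives
with respect to $\sqrt\hbar$ and $y$ are bounded by polynomials in $s'$ times
$e^{-\kappa(s^2+s'^2)}$. Outside this square $q+q'\ge\delta^2/\hbar$, so that
region contributes an exponentially small operator. Taylor's formula now gives
$T=T^0+\sqrt\hbar\,T^1+O(\hbar)$, together with two $y$-derivatives. The
kernel of $T^0$ is even under $(s,s')\to(-s,-s')$ and that of $T^1$ is odd. If
$\Pi_\pm$ project on even and odd functions of $s$, then $T^0$ commutes with
$\Pi_\pm$, and $E_j=T_j-T^0_j$ satisfies
\begin{equation}\label{E}
\|E_j\|_*\le C\sqrt\hbar,\qquad\|\Pi_\pm E_j\Pi_\pm\|_*\le C\hbar .
\end{equation}

The products $M_{i,j}=T_i^0\cdots T_j^0$ (equal to $1$ if $j<i$) are Gaussian
integrals, whose determinant cancels the one in Eq.~(\ref{J}). With $g$ the
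inverse on the sites $1,\dots,k$, one finds
\begin{equation}\label{M}
M_{1,k+1}=\cM(g_{11},g_{1k},g_{kk};y_{k+1}),\qquad
M_{1,k}v=(1-rg_{11})^{1/2}e^{(g_{11}-1-\kappa)s^2},
\end{equation}
where $\cM(a,b,c;y)$ has the kernel
\begin{equation}\label{calM}
\pi^{-1/2}\exp\bigl\{(a-1-\kappa)s^2+2bss'+[c+1+\kappa-\Phi''(y)]s'^2\bigr\}
J(a,b,c)K(y).
\end{equation}
Let $a,b,c$ be complex, with $|a|+|b|$ and $|c|+|b|$ at most $(1+\theta)/2$.
The exponential is then bounded by $e^{-\kappa(s^2+s'^2)}$, and the argument
of $\varphi$ in Eq.~(\ref{J}) has norm at most $|c|+|b|<1$. So $\cM$ and its
$y$-derivatives are bounded analytic functions of $a,b,c$ in this domain.

We now substitute for $a,b,c$ functions of the $y_j$ such that
$\|a\|_*,\|c\|_*\le\bar a$ and $\|b\|_*\le\bar b$, where
$\bar a+\bar b\le\theta$. Cauchy's estimates, with radii that exceed
$\bar a,\bar b$ by $(1-\theta)/4$, show that the Taylor series of $\cM$
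converges geometrically in the norm $\|\cdot\|_*$. Hence $\|\cM\|_*\le C$, and
for two triples with the same bounds $\bar a,\bar b$,
\begin{equation}\label{Lip}
\|\cM(a,b,c;y)-\cM(a',b',c';y)\|_*\le
C(\|a-a'\|_*+\|b-b'\|_*+\|c-c'\|_*).
\end{equation}
In the same way $M_{1,k}v$ is a Lipschitz function of $g_{11}$. The operator
$\cM(a,0,c;y)$ annihilates odd functions. Together with Eqs.~(\ref{gbar}) and
(\ref{M}) this yields, for products of any length,
\begin{equation}\label{Mbounds}
\|M_{i,j}\|_*\le C,\qquad\|M_{i,j}\Pi_-\|_*\le C\theta^{j-i},\qquad
\ell M_{i,j}v=1 .
\end{equation}

A correction of order $\sqrt\hbar$ thus changes the parity, and it decays
unless a second one follows within a few steps. This is why the error per step
is of order $\hbar$. To make this precise, put
$\varphi_j=T_j\cdots T_nv_\hbar$. Iteration of
$\varphi_j=T_j^0\varphi_{j+1}+E_j\varphi_{j+1}$ gives
\begin{equation}\label{Duhamel}
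\varphi_j=M_{j,n}v+\sum_{k=j}^{n+1}M_{j,k-1}\rho_k,\qquad
\rho_k=E_k\varphi_{k+1}\ \ (k\le n),\qquad\rho_{n+1}=v_\hbar-v .
\end{equation}
Let $I_j^\pm=\max_{k\ge j}\|\Pi_\pm\varphi_k\|_*$. By Eqs.~(\ref{E}) and
(\ref{Mbounds}),
\[
I_j^-\le C(\sqrt\hbar\,I_j^++\hbar I_j^-),\qquad
I_j^+\le C+C\sum_{k>j}(\hbar I_k^++\sqrt\hbar\,I_k^-).
\]
For small $\hbar$ the first inequality gives $I_j^-\le C\sqrt\hbar\,I_j^+$.
The second then gives $I_j^+\le Ce^{C\hbar t}$, by induction downward in $j$.
Consequently
\begin{equation}\label{rho}
\|\Pi_+\rho_k\|_*\le C\hbar\,e^{C\hbar t},\qquad
\|\Pi_-\rho_k\|_*\le C\sqrt\hbar\,e^{C\hbar t}.
\end{equation}
Since $\ell$ vanishes on odd functions,
\begin{equation}
\|B-1\|_*=\Bigl\|\sum_{k=1}^{t}\ell M_{1,k-1}\Pi_+\rho_k\Bigr\|_*
\le C\hbar t\,e^{C\hbar t}.
\end{equation}
In view of Eq.~(\ref{ZB}), this proves Eq.~(\ref{main1}).

To reach $t\sim1/\hbar$ we follow Kaplan's idea of cutting $G_t$ into blocks
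of fixed length. For this we prove the approximate multiplicativity that he
derived heuristically \cite{Kaplan98}. For $1\le j\le n$,
\[
G_t-G_{t-j}G_j=Z_t\bigl[\ell T_1\cdots T_{j-1}(T_j-v_\hbar\ell)
\varphi_{j+1}\bigr].
\]
The left factor has the expansion
$\ell T_1\cdots T_{j-1}=\ell M_{1,j-1}+\sum_{k<j}\rho_k'M_{k+1,j-1}$, with
$\rho'_k=\ell T_1\cdots T_{k-1}E_k$. The induction above, run from the left,
bounds its even and odd parts like those of $\varphi_j$, and shows that
$\rho_k'$ obeys Eq.~(\ref{rho}). By Eq.~(\ref{E}) we may then replace
$T_j-v_\hbar\ell$ by $T_j^0-v\ell$, at a cost $C\hbar e^{C\hbar t}$. After
both factors are expanded, each term contains an operator
$X=M_{j-i,j-1}(T_j^0-v\ell)M_{j+1,j+i'}$ with $i,i'\ge0$. It commutes with
$\Pi_\pm$ and satisfies
\begin{equation}\label{X}
\begin{gathered}
\|X\|_*\le C(\theta^i+\theta^{i'}),\qquad\|\ell X\|_*\le C\theta^{i'},\qquad
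\|Xv\|_*\le C\theta^i,\\
\|X\Pi_-\|_*\le C\theta^{i+i'},\qquad\ell Xv=0 .
\end{gathered}
\end{equation}
The last two relations follow from Eq.~(\ref{Mbounds}). For the first three,
note that inserting $v\ell$ in place of $T_j^0$ preserves the form (\ref{M}),
except that walks through site $j$ are omitted from $g$. This changes $a,b,c$
by at most $C\theta^i$, $C\theta^{i+i'}$, $C\theta^{i'}$, respectively. Now
use Eq.~(\ref{Lip}), together with the facts that $\ell\cM$ does not depend on
$a,b$ and that $Mv$ depends only on $a$. (For $i'=0$ the first two bounds are
trivial.)

The terms with two odd factors $\rho',\rho$ sum to $O(\hbar)$, as do the terms
with a single even factor. Those with two even factors sum to
$O(\hbar^2t)$. All these bounds carry a factor $e^{C\hbar t}$, so that
\begin{equation}\label{mult}
\|G_t-G_{t-j}G_j\|\le C\hbar\,e^{C\hbar t}.
\end{equation}
The cost of a cut is of order $\hbar$, however long the blocks are on the
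scale $1/\hbar$.

For a block of fixed length $L$ we evaluate Eq.~(\ref{B}) by ordinary
stationary phase. The Gaussian covariance is $-i\hbar g$, and the cubic and
quartic terms of $D$ are
$\sum_j(\frac13V_j'''\xi_j^3+\frac18V_j''''\xi_j^4)$, where the index denotes
the argument $y_j$. Define
\begin{equation}
Y=\sum_jV_j''''g_{jj}^2,\qquad
P_{jk}=V_j'''V_k'''g_{jj}g_{jk}g_{kk},\qquad
Q_{jk}=V_j'''V_k'''g_{jk}^3,
\end{equation}
and let $P,Q$ be the sums over $j,k$. In units of $i\hbar$, the determinant to
second order contributes $\frac14Q-\frac14Y-\frac18P$ and the quartic term
contributes $\frac38Y$. The product of the determinant and the cubic term
gives $\frac12P$, and the square of the cubic term gives
$-\frac12P-\frac13Q$. Hence
\begin{equation}\label{eta}
B=1+i\hbar\eta_L+O(\hbar^2),\qquad\eta_L=\tfrac18Y-\tfrac18P-\tfrac1{12}Q .
\end{equation}
At fixed $L$ the remainder is $O(\hbar^2)$ with all its $y$-derivatives, hence
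also in the norm $\|\cdot\|_*$.

We now evaluate $\eta_L$ on classical trajectories, and write
$\langle\cdots\rangle$ for the uniform average over the initial point on the
torus. If $g$ is replaced by the inverse on the infinite trajectory, and the
sums over $k$ are extended to all sites, $\eta_L$ changes by $O(1)$ because of
the walk expansion. It then becomes the sum of a continuous phase space
function along the trajectory. By the ergodic theorem the limit
\begin{equation}\label{Omega}
\Omega=\lim_{L\to\infty}\langle\eta_L\rangle/L
\end{equation}
exists, and $\langle(\eta_L/L-\Omega)^2\rangle\to0$.

We also use three standard facts about the quantization $\hat b$ of smooth
functions $b$ on the torus \cite{BDB}. For $N\to\infty$, the operator
$U^{-1}\hat bU$ approaches in norm the quantization of the classically evolved
function, $\|\hat b\hat b'-\widehat{bb'}\|\to0$, and
$N^{-1}{\rm Tr}\,\hat b\to\langle b\rangle$. Applied to the Fourier series of
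a smooth weight $X$ they give $\|Z_L[X]\|_2^2\to\langle|X|^2\rangle$. With
$W=e^{i\Omega\hbar}U$ it follows that
\[
\|G_L-W^L\|_2=\hbar L\,\langle(\eta_L/L-\Omega)^2\rangle^{1/2}+o(\hbar).
\]
For $L\le t\le\Theta/\hbar$, Eqs.~(\ref{main1}) and (\ref{mult}) imply
$\|G_t-W^LG_{t-L}\|_2\le C_\Theta(\hbar+\|G_L-W^L\|_2)$, with $C_\Theta$
independent of $L$. We apply this at most $\Theta/(\hbar L)$ times and use the
unitarity of $W$. The last, incomplete block costs $O(\hbar L)$. Thus
\[
\limsup_{\hbar\to0}\max_{t\le\Theta/\hbar}\|G_t-W^t\|_2\le
\Theta C_\Theta\bigl[L^{-1}+\langle(\eta_L/L-\Omega)^2\rangle^{1/2}\bigr].
\]
Letting $L\to\infty$, as in the proof of quantum ergodicity, gives the limit
in Eq.~(\ref{main2}).

It remains to show that $\Omega>0$. Let $u_j$ and $w_j$ be the determinants of
$H$ restricted to the sites before and after $j$. Then $g_{jk}=u_jw_k/\det H$
for $j\le k$, and both $u_{j+1}/u_j$ and $w_j/w_{j+1}$ are at least $\mu-1$.
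The pair $(x_{L-1},x_L)$ forms area-preserving coordinates on the torus. The
derivative $\partial$ with respect to $x_{L-1}$ satisfies $\partial x_k=w_k$,
so that
\[
\partial g_{jj}=-\sum_kg_{jk}^2V_k'''w_k,\qquad
\partial\ln w_j=\sum_{k>j}\bigl(g_{kk}-g_{jk}^2/g_{jj}\bigr)V_k'''w_k .
\]
The ratio $w_k/w_j$ equals $g_{jk}/g_{jj}$ for $k\ge j$ and $g_{kk}/g_{jk}$
for $k\le j$. A partial integration over the torus therefore gives
\[
\langle V_j''''g_{jj}^2\rangle=-\langle V_j'''\,\partial(g_{jj}^2/w_j)\rangle
=\Bigl\langle2\sum_{k\le j}P_{jk}+\sum_{k>j}(P_{jk}+Q_{jk})\Bigr\rangle .
\]
Summing over $j$, with $P_{jj}=Q_{jj}$, we find
$\langle Y\rangle=\frac12\langle3P+Q\rangle$ and hence
$\langle\eta_L\rangle=\frac1{48}\langle3P-Q\rangle$. Put
$z_j=V_j'''g_{jj}^{3/2}$ and $\zeta_j=\frac12\ln(u_j/w_j)$. Since
$g_{jk}=(g_{jj}g_{kk})^{1/2}e^{-|\zeta_j-\zeta_k|}$, we arrive at
\begin{equation}\label{positive}
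\langle\eta_L\rangle=\frac1{48}\sum_{j,k}
\bigl\langle z_jz_k(3e^{-|\zeta_j-\zeta_k|}-e^{-3|\zeta_j-\zeta_k|})\bigr\rangle
=\int\frac{d\omega}{2\pi}\,
\frac{\bigl\langle|\sum_jz_je^{i\omega\zeta_j}|^2\bigr\rangle}
{(1+\omega^2)(9+\omega^2)} .
\end{equation}

The points $\zeta_j$ are at least $\ln(\mu-1)$ apart. Take a smooth even
function that equals one at the origin and vanishes from that distance on. Its
Fourier transform is bounded by $C/[(1+\omega^2)(9+\omega^2)]$. Used as the
weight in the last integral, it gives $\sum_j\langle z_j^2\rangle$, so this
sum is at most $C\langle\eta_L\rangle$. Since $g_{jj}\ge1/\max\Phi''$ and each
$x_j$ is uniformly distributed,
\begin{equation}\label{lower}
\Omega\ge C^{-1}\int_0^1V'''(x)^2\,dx .
\end{equation}
The right-hand side vanishes only for constant $V$. This completes the proof
of Eq.~(\ref{main2}).

For the linear map any two positions $x_j,x_k$ are independent. To lowest
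order in $V$ only the diagonal of Eq.~(\ref{positive}) survives, and
$\Omega\approx\frac1{24}(m^2-4)^{-3/2}\int_0^1V'''(x)^2dx$. The estimate
$\|G_N-U^N\|_2^2=O(\hbar)$ of Ref.~\cite{Kaplan98} omits this phase and in
general can hold only after its removal. The effect is easily missed: for the
parameters used there the lowest-order formula gives a phase of about
$3\times10^{-3}$ at $t=N$. The possibility of an overall spectral shift was
noted in Ref.~\cite{Kaplan04}, and such a shift is known in billiards
\cite{Boasman}.

We turn to the wave packets of Ref.~\cite{SB}, which have the form
$\Psi=fe^{i\sigma/\hbar}$ with
\begin{equation}\label{packet}
f(x)=(\alpha/\pi\hbar)^{1/4}e^{-\alpha(x-x_c)^2/2\hbar},\qquad
\sigma(x)=p_cx+\tfrac12\beta(x-x_c)^2 .
\end{equation}
The corresponding state on the torus is
$\per\Psi(x)=N^{-1/2}\sum_l\Psi(x+l)$, $x\in\Lambda$. For
$\hbar\le\alpha\le1$ the width of $f$ lies between $\sqrt\hbar$ and $1$.
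Therefore $\|\per f\|\le C$, and the same holds if $f$ is multiplied by a
fixed power of $|x-x_c|\sqrt{\alpha/\hbar}$. The Berry-Balazs approximation
transports the line $p_0=\sigma'(x_0)$ and the density $f^2$ classically,
\begin{equation}\label{BB}
\Psi_t(x_t)=f(x_0)\,(dx_t/dx_0)^{-1/2}e^{i[\sigma(x_0)+S]/\hbar}.
\end{equation}
Its sum over branches is $\per\Psi_t$. We first take an elongated packet, with
$\hbar\le\alpha\le\min(\kappa,1)$ and $|\beta|\le1$.

We repeat the derivation of Eq.~(\ref{B}) with the action $\sigma(x_0)+S$ and
with $x_0$ as an additional variable. The Hessian is still at least $\mu-2$,
and its determinant is $dx_t/dx_0$. The shifts $k$ and the cutoff $\chi$
involve only $x_1,\dots,x_n$, while $f$ provides rapid decay in $x_0$. The
quotient of $\mathbb Z^{n+1}$ is now infinite cyclic, again generated by
$e_n$, which matches the unrestricted sum over $l$. We obtain
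\begin{gather}
\per\Psi_t(y_t)=N^{-1/2}\sum_{y_0\in N^{-1}\mathbb Z}\
\sum_{y_1,\dots,y_n\in\Lambda}e^{i\sigma(y_0)/\hbar}\,
(\ell_{y_0}\varphi_1)\prod_{j=0}^nU(y_{j+1},y_j),\label{BBsum}\\
\ell_{y_0}\varphi=(iN)^{1/2}\!\int\! d\xi\,f(y_0+\xi)\,
e^{-i[\Delta(y_0,\xi)+\beta\xi^2/2]/\hbar+(1+\kappa)q}\,
[K(y_0+\xi)\varphi](s;-\beta),
\end{gather}
with the integral along the contour (\ref{contour}). Because
$|e^{-i\beta\xi^2/2\hbar}|\le e^q$, the last exponential is bounded by
$e^{-\kappa q}$. If the factor $f$ is omitted, the Taylor expansion used for
$T$ shows that this functional is within $C\sqrt\hbar$ of
\[
\ell'\varphi=(\pi r_0)^{-1/2}\int ds\,e^{(1+\kappa-1/r_0)s^2}\varphi(s;r_0),
\qquad r_0=\frac1{\Phi''(y_0)+\beta}<1 .
\]
On the contour $({\rm Im}\,\xi)^2\le\hbar q$. Integrating $f'$ along the
segment from $y_0$ to $y_0+\xi$ therefore gives
\[
\bigl\|\per|f(\cdot+\xi)-f|\,\bigr\|\le C\sqrt\alpha\,(1+s^2)e^{\alpha q/2}.
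\]
So the function $y_0\mapsto\|\ell_{y_0}-f(y_0)\ell'\|$ has a periodization of
norm at most $C\sqrt\alpha$. Expanding $\varphi_1$ in products, as for
Eq.~(\ref{ZB}), we see that replacing $\ell_{y_0}$ by $f(y_0)\ell'$ changes
the state (\ref{BBsum}) by at most $C\sqrt\alpha\,\|\varphi_1\|_*$.

Next we replace $\ell'$ by $\ell$. Both vanish on odd functions, and Gaussian
integration gives
\[
\ell'M_{1,n}v=1,\qquad
\ell'\cM(a,b,c;y)=\ell\cM\Bigl(0,0,c+\frac{r_0b^2}{1-r_0a};y\Bigr).
\]
The shift of $c$ has norm at most $\bar b$, so Eq.~(\ref{Lip}) gives
$\|(\ell'-\ell)M_{1,k}\|_*\le C\theta^k$. By Eqs.~(\ref{Duhamel}) and
(\ref{rho}), $\|(\ell'-\ell)\varphi_1\|_*\le C\hbar e^{C\hbar t}$. Since
$\ell\varphi_1=B$, we conclude that
\begin{equation}\label{BBG}
\|\per\Psi_t-G_t\,\per\Psi\|\le C\sqrt\alpha\,e^{C\hbar t}.
\end{equation}

An initially round packet $\psi=\per\Psi$, with $\alpha=1$ and $\beta=0$, is
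first propagated as a Gaussian \cite{CR,SB}. By Poisson summation,
periodization converts the evolution on the line into $U$. Expanding $\Phi$ to
second order about $x_c$ maps a Gaussian to a Gaussian, with
$\beta+i\alpha\to-1/[\Phi''(x_c)+\beta+i\alpha]$. Thus $|\beta+i\alpha|\le1$
at all times, and at each step $\alpha$ is divided by a number between
$(\mu-1)^2$ and $C$. The neglected phase is at most $C|x-x_c|^3/\hbar$, which
causes an error $C\sqrt\hbar\,\alpha^{-3/2}$ in norm. We switch to
Eq.~(\ref{BB}) at the first time $t_0\le C\ln(1/\hbar)$ at which
$\alpha\le\hbar^{1/4}$, and call the resulting state $\psi_t^{\rm WKB}$.

The errors before $t_0$ grow geometrically and sum to $O(\hbar^{1/8})$. Also
$\sqrt\alpha\le\hbar^{1/8}$ in Eq.~(\ref{BBG}), and
$\|G_{t-t_0}U^{t_0}-G_t\|\le C\hbar t_0e^{C\hbar t}$ by Eqs.~(\ref{main1}) and
(\ref{mult}). Hence
$\|\psi_t^{\rm WKB}-G_t\psi\|\le C\hbar^{1/8}e^{C\hbar t}$, and for every
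initial center $(x_c,p_c)$
\begin{equation}\label{main3}
\|\psi_t^{\rm WKB}-U^t\psi\|\le C(\hbar^{1/8}+\hbar t)\,e^{C\hbar t}.
\end{equation}
The average of $|\psi\rangle\langle\psi|$ over the center is $1/N$ times the
unit matrix, as one sees by integrating first over $p_c$.
Equation~(\ref{main2}) then gives, uniformly for $t\le\Theta/\hbar$,
\begin{equation}\label{main4}
\bigl\langle\|\psi_t^{\rm WKB}-U^t\psi\|^2\bigr\rangle
=4\sin^2(\Omega\hbar t/2)+o(1).
\end{equation}
So the error vanishes when $\hbar t\to0$, and it is of order one at the time
\begin{equation}\label{tau3}
\tau_3=\frac{A}{\Omega\hbar},
\end{equation}
where we have restored the area $A$ of the torus.

The bounds on the propagator extend to $d$ degrees of freedom. Let
$\Phi=\frac12x\cdot mx+V(x)$, with $m$ a symmetric integer matrix and $V$
analytic and periodic on $\mathbb R^d$. We assume that the eigenvalues of the
Hessian $\Phi''$ are everywhere at least $\mu>2d$, and put $\theta=2d/\mu$ and
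$\kappa=(\mu-2d)/4$. The prefactors in Eqs.~(\ref{U}) and (\ref{G}) become
$(iN)^{-d/2}$. The trajectories are labeled by
$\mathbb Z^{nd}/H_0\mathbb Z^{nd}$, and Poisson summation gives
Eq.~(\ref{B}) with the prefactor $(iN)^{nd/2}$. We read the contour
(\ref{contour}) as a vector equation, with $q=s\cdot h$. The inequalities
(\ref{decay}) persist, because $h$ is parallel to $s$ and
$(s-s')\cdot[h(s)-h(s')]\ge0$.

The slope $r$ and the arguments $a,b,c$ are now $d\times d$ matrices, and
\[
\begin{gathered}
K\varphi=\det(\Phi''-r)^{1/2}\,\varphi\bigl((\Phi''-r)^{-1}\bigr),\\
J\varphi=\det(1-ra)^{1/2}\,\varphi\bigl(c+b^Tr(1-ar)^{-1}b\bigr).
\end{gathered}
\]
In the norm of $\varphi$ we give a monomial of degree $l$ in the entries of
$r$ the weight $d^{-l}$. For a matrix $a$, let $|a|$ be $d$ times the largest
norm of an entry. Then
\[
|ab|\le|a||b|,\quad\|{\rm Tr}\,a\|\le|a|,\quad
\|s\cdot as'\|\le|a||s||s'|,\quad|r|=1,\quad|\Phi''(y)^{-1}|\le\theta/2 .
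\]
These are the properties used in the estimates of $g$, $K$, and $\cM$. (The
determinants are bounded through the series for ${\rm Tr}\ln$.) The parity
argument does not involve the dimension. Hence Eqs.~(\ref{main1}) and
(\ref{mult}) hold for every $d$. The range $t\ll1/\hbar$ cannot be enlarged in
general: for $d$ uncoupled nonlinear maps $G_t$ and $U$ are tensor products,
and the positive constants $\Omega$ add.

In conclusion, for the maps (\ref{map}) with $\Phi''>2$ the WKB wave function
stays accurate for all $t\ll A/\hbar$. The merging of the branches of the
Wigner function at a logarithmic time does not limit it, in agreement with the
objection of Ref.~\cite{TH}. The approximation does fail at times of order
$A/\hbar$ whenever the map is nonlinear, but in mean square only by a phase
common to all initial states. Once that phase is removed, the sum over
classical trajectories remains correct in mean square up to any fixed multiple
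of the Heisenberg time. We have not determined the rate of convergence in
Eq.~(\ref{main2}), nor the time at which the corrected sum fails. The proof
uses analyticity and the absence of caustics, so it does not cover the
ordinary kicked rotator or Hamiltonian flows.

\end{document}
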